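\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}

\begin{document}
\title{Blow-up from the mass alone for the parabolic-parabolic Keller-Segel system in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solution of the parabolic-parabolic Keller-Segel system in the plane with mass above $8\pi$ is unbounded, provided the chemo-attractant diffuses at least twice as fast as the cells. The ratio two cannot be lowered. The blow-up time is finite for all data of mass below $16\pi$, and for radial data of any mass. For equal diffusivities the same conclusions hold above the mass $25\pi/3$. The proof rests on the hybrid Wasserstein--$L^2$ gradient flow structure of the system, from which we derive a monotonicity formula and a logarithmic lower bound on the free energy.
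\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
Consider cells of density $u$ which move up the gradient of a substance $v$ that they secrete. In the absence of degradation, the model of Keller and Segel \cite{KS} reads
\[
\partial_t u=D_1\Delta u-\chi\Div(u\nabla v),\qquad \partial_t v=D_2\Delta v+\beta u ,
\]
with positive constants $D_1$, $D_2$, $\chi$, $\beta$. Setting $\rho=\chi\beta u/(D_1D_2)$, $\phi=\chi v/D_1$, $\tau=D_1/D_2$, and taking $D_1t$ as the new time, we arrive at
\begin{equation}\label{ks}
\left\{
\begin{array}{l}
\partial_t\rho=\Delta\rho-\Div(\rho\nabla\phi),\\[2mm]
\tau\,\partial_t\phi=\Delta\phi+\rho,
\end{array}
\right.
\qquad (t,x)\in(0,\infty)\times\R^2 .
\end{equation}
Throughout, the initial data satisfy
\begin{equation}\label{data}
0\le\rho_0\in L^1\cap L^\infty(\R^2),\qquad |x|^2\rho_0\in L^1(\R^2),\qquad \phi_0\in H^1\cap W^{1,\infty}(\R^2).
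\end{equation}
The mass $M=\int\rho_0\dd x$ is conserved.

When $\tau=0$ the mass decides the fate of the solution. The second moment $I=\int|x|^2\rho\dd x$ has the constant derivative $4M-M^2/(2\pi)$, so all solutions with $M>8\pi$ blow up in finite time, whereas those with $M\le8\pi$ are global \cite{BDP,BCM}.

When $\tau>0$, solutions with $M<8\pi$ are still global \cite{CC,Mi13,BCK}; see \cite{Ho} for their boundedness in the radial case. Above $8\pi$ there is no closed equation for $I$, and blow-up is known for particular data. Radial solutions with a prescribed singular behaviour are constructed in \cite{HV} in a disc and in \cite{Sch} in the plane. Finite time blow-up of radial solutions under an assumption on the initial energy is proved in \cite{MW,Mi20}, following the method introduced by Winkler \cite{Wi} in higher dimensions. In the other direction, a datum of any mass gives a global solution if $\tau$ is large enough \cite{BGK}.

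Biler, Corrias and Dolbeault \cite{BCD} studied the threshold through the forward self-similar solutions of \eqref{ks}. They showed that these solutions can have mass above $8\pi$ when $\tau$ is large, and that they cannot when $\tau\le1/2$. This leaves open the question whether, for small $\tau$, a mass above $8\pi$ makes \emph{every} solution blow up, as it does for $\tau=0$. We are not aware of an answer for any $\tau>0$, even among radial solutions. We show here that the answer is yes exactly when $\tau\le1/2$.

\subsection{The gradient flow structure}
The free energy of \eqref{ks} and its dissipation are
\begin{align*}
\EE[\rho,\phi]&=\int_{\R^2}\Big(\rho\log\rho-\rho\phi+\frac12|\nabla\phi|^2\Big)\dd x,\\
\DD[\rho,\phi]&=\int_{\R^2}\frac{|J|^2}{\rho}\dd x+\frac1\tau\|\Delta\phi+\rho\|_2^2,\qquad J:=\rho\nabla\phi-\nabla\rho .
\end{align*}
Blanchet, Carrillo, Kinderlehrer, Kowalczyk, Lauren\c cot and Lisini \cite{BCK} constructed solutions of subcritical mass by treating the system as the gradient flow of $\EE$ in a hybrid metric, which is the Wasserstein distance for $\rho$ and a multiple of the $L^2$ distance for $\phi$. In this picture $\DD$ is both the squared speed of the solution and the squared slope of $\EE$, and each of them can be tested on a pair $(\zeta,w)$ made of a vector field and a function. We use this idea in the supercritical range, where $\EE$ is unbounded from below.

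Testing the speed gives, along a solution,
\begin{equation}\label{speed}
\DD\ge 2\int J\cdot\zeta\dd x-\int\rho|\zeta|^2\dd x+2\tau\int w\,\partial_t\phi\dd x-\tau\int w^2\dd x .
\end{equation}
Testing the slope along $({\rm id}+\delta\zeta)_\#\rho$ gives
\begin{equation}\label{slope}
\Big|\int\rho\,(\Div\zeta+\zeta\cdot\nabla\phi)\dd x\Big|=\Big|\int J\cdot\zeta\dd x\Big|\le\sqrt{M\DD}\;\|\zeta\|_\infty .
\end{equation}
Both are direct consequences of the Cauchy-Schwarz inequality.

\subsection{Main results}
Define $M_\tau:=8\pi$ for $0<\tau\le1/2$, and
\begin{equation}\label{Mtau}
M_\tau:=\inf\left\{\frac{\pi\,(b^3-2)}{3\tau\,(b-1-\tau)}\;:\; b\ge2,\ b>1+\tau\right\}\qquad\text{for }\tau>\frac12 .
\end{equation}
Since $4\tau(b-1-\tau)\le(b-1)^2$ and $b^3-2-6(b-1)^2=(b-2)^3$, we always have $M_\tau\ge8\pi$. The choice $b=3$ gives $M_1\le25\pi/3$.

\begin{theorem}[Blow-up]\label{main1}
Let $\tau>0$, let $(\rho_0,\phi_0)$ satisfy \eqref{data}, and let $T_*$ be the existence time of the solution of \eqref{ks}. Assume that $M>M_\tau$.
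\begin{itemize}
\item[(i)] The density $\rho$ is unbounded on $(0,T_*)\times\R^2$. More precisely, either $T_*<\infty$, or there is $\gamma>0$ such that
\[
\limsup_{t\to\infty}\;t^{-\gamma}\log\|\rho(t)\|_\infty=\infty .
\]
\item[(ii)] If $M<16\pi$, then $T_*<\infty$.
\item[(iii)] If the data are invariant under the rotation of angle $2\pi/k$ for an integer $k\ge2$, and $M<8\pi k$, then $T_*<\infty$. In particular $T_*<\infty$ for all radial data.
\end{itemize}
\end{theorem}

\begin{theorem}[Optimality of $\tau=1/2$]\label{main2}
For every $\tau>1/2$, the system \eqref{ks} has a global, bounded, radial solution whose data satisfy \eqref{data} and $M>8\pi$.
\end{theorem}

Thus the supremum of the masses of global bounded solutions equals $8\pi$ if and only if $\tau\le1/2$. For $\tau=1$ it lies in $(8\pi,25\pi/3]$. Theorem~\ref{main1} makes no assumption on the energy or on the concentration of the data. Two points are left open. For data without symmetry and $M\ge16\pi$, we do not exclude the infinite time alternative in (i). For $\tau>1/2$, we do not claim that $M_\tau$ is optimal.

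\medskip
Let us describe the proof. On a self-similar solution the free energy equals $-M\log t$ up to a constant. We show that a global solution with $M>M_\tau$ must lose energy faster than this, and then that it cannot.

The first difficulty is the time lag between $\rho$ and $\phi$, which spoils the second moment identity. In Section~\ref{sec:upper} we insert a self-similar pair $(\zeta,w)$ in \eqref{speed}, chosen so that all the terms which are not explicit form a time derivative. As in the flow interchange argument of \cite{MMS,BCK}, the auxiliary functional that appears is the sum of a functional of $\rho$ and a functional of $\phi$. The result is a monotonicity formula. For $\tau\le1/2$ it gives $\EE\le-(2M-8\pi)\log t+C$.

The second difficulty is that the Onofri inequality gives no lower bound on $\EE$ above $8\pi$. In Section~\ref{sec:lower} we bound $-\EE$ by the logarithm of $\DD$ instead. The strategy of bounding the energy by a sublinear function of its dissipation comes from \cite{Wi,MW}, and a logarithmic bound for radial functions in a disc is proved in \cite{MLL}. To dispense with symmetry we use \eqref{slope} with dilations localised at every point and every scale, together with the symmetrisation of the interaction used in \cite{SS} for $\tau=0$. The errors turn out to be summable over the scales.

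\section{Preliminaries}

\subsection{Solutions}\label{sec:sol}
We recall the standard local theory. For data as in \eqref{data}, a contraction argument on the Duhamel formulas gives a unique maximal solution on $[0,T_*)$ such that $\rho$ is bounded in $L^1\cap L^\infty$ and $\nabla\phi$ is bounded in $L^\infty$ on compact subintervals. If $T_*<\infty$, then $\|\rho(t)\|_\infty$ is unbounded as $t\to T_*$. By uniqueness, rotational symmetries of the data are preserved.

For $t>0$ the solution is smooth, $\rho$ is positive and has mass $M$ and finite second moment $I(t)$, and $\phi\in C((0,T_*);H^2)\cap C^1((0,T_*);L^2)$. The functions $I(t)$ and $\EE(t)=\EE[\rho(t),\phi(t)]$ are locally absolutely continuous on $(0,T_*)$, with
\begin{equation}\label{ident}
\EE'(t)=-\DD(t),\qquad I'(t)=2\int x\cdot J\dd x ;
\end{equation}
see for instance \cite{CC,Mi13} for the energy identity. Finally, the heat kernel at time $s$ has $L^2$ norm $(8\pi s)^{-1/2}$, so Duhamel's formula gives a constant $L$ such that
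\begin{equation}\label{L2}
\|\phi(t)\|_2\le L\sqrt t\qquad\text{for }1\le t<T_* .
\end{equation}

\subsection{The Bessel potential}
Let $G$ be the kernel of $(1-\Delta)^{-1}$ in $\R^2$. It is radial and satisfies
\begin{equation}\label{G}
0<G(x)\le C+\frac1{2\pi}\log_+\frac1{|x|},\qquad |\nabla G(x)|\le\frac1{2\pi|x|},\qquad \Big|\nabla G(x)+\frac{x}{2\pi|x|^2}\Big|\le C .
\end{equation}
Given a density $\rho$ of mass $M$, we write
\[
V:=G*\rho,\qquad m(x,\sigma):=\int_{B(x,\sigma)}\rho\dd y .
\]
By \eqref{G} and Fubini's theorem,
\begin{equation}\label{Vm}
0\le V(x)\le CM+\frac1{2\pi}\int_0^1m(x,\sigma)\frac{\dd\sigma}{\sigma}.
\end{equation}

\subsection{A lower bound on the entropy}
If $q$ is positive and integrable and $\rho\log q\in L^1$, Jensen's inequality gives
\begin{equation}\label{gibbs}
\int\rho\log\rho\dd x\ge\int\rho\log q\dd x-M\log\Big(\frac1M\int q\dd x\Big).
\end{equation}

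\section{Upper bound on the free energy}\label{sec:upper}

\subsection{A monotonicity formula}
We use the similarity variable $\eta:=\tau|x|^2/(4t)$.

\begin{proposition}[Monotonicity formula]\label{mono}
Let $H\in W^{2,\infty}(0,\infty)$ decay exponentially together with $H'$ and $H''$, and set
\[
\Gamma_H:=M\inf_{\eta\ge0}\Big(\frac\eta\tau+2H(\eta)\Big)-4\pi\int_0^\infty(H-H')^2\dd\eta .
\]
Then, for every solution of \eqref{ks} with data as in \eqref{data}, the function
\[
t\longmapsto\EE(t)+\frac{I(t)}{2t}-\frac{2\tau}{t}\int\phi(t,x)\,H'(\eta)\dd x+\Gamma_H\log t
\]
is non-increasing on $(0,T_*)$.
\end{proposition}

\begin{proof}
We apply \eqref{speed} with
\[
\zeta=\frac{x}{2t},\qquad w=w_1+w_2,\qquad w_1=\frac{H(\eta)}t,\qquad w_2=-\frac{H'(\eta)}t .
\]

\noindent$\bullet$ The Wasserstein part: by \eqref{ident},
\[
2\int J\cdot\zeta\dd x-\int\rho|\zeta|^2\dd x=\frac{I'}{2t}-\frac{I}{4t^2}=\frac{\rm d}{{\rm d}t}\Big(\frac I{2t}\Big)+\frac1t\int\rho\,\frac\eta\tau\dd x .
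\]

\noindent$\bullet$ The $L^2$ part: a direct computation gives
\[
\Delta w_1=\frac{\tau}{t^2}\,(\eta H''+H')=\tau\,\partial_tw_2 .
\]
The equation for $\phi$ therefore yields $\tau\int w_1\partial_t\phi=\tau\int\phi\,\partial_tw_2+\int\rho\,w_1$, that is,
\[
2\tau\int w\,\partial_t\phi\dd x=2\tau\frac{\rm d}{{\rm d}t}\int\phi\,w_2\dd x+\frac2t\int\rho\,H(\eta)\dd x .
\]
For radial integrands ${\rm d}x=(4\pi t/\tau)\dd\eta$, so that
\[
\tau\int w^2\dd x=\frac{4\pi}t\int_0^\infty(H-H')^2\dd\eta .
\]

Adding these identities in \eqref{speed}, we find
\[
\DD\ge\frac{\rm d}{{\rm d}t}\Big(\frac I{2t}+2\tau\int\phi\,w_2\dd x\Big)+\frac{\Gamma_H}t ,
\]
and the claim follows from $\EE'=-\DD$.
\end{proof}

\subsection{Choice of the profile}

\begin{corollary}[Decay of the free energy]\label{decay}
If $M>M_\tau$ and $T_*=\infty$, there are $\delta>0$ and $C>0$ such that
\[
\EE(t)+\frac{I(t)}{2t}\le-(M+\delta)\log t+C\qquad\text{for all }t\ge1 .
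\]
\end{corollary}

\begin{proof}
Since $\|w_2(t)\|_2=Ct^{-1/2}$, the term $\int\phi\,w_2\dd x$ is bounded for $t\ge1$ by \eqref{L2}. It is thus enough to find $H$ with $\Gamma_H>M$.

\noindent$\bullet$ The case $\tau\le1/2$: take $H(\eta)=\ee^{-\eta}$. Then $\eta/\tau+2H\ge2\eta+2\ee^{-\eta}\ge2$, and $4\pi\int(H-H')^2\dd\eta=8\pi$. Hence $\Gamma_H=2M-8\pi>M$.

\noindent$\bullet$ The case $\tau>1/2$: choose $b$ admissible in \eqref{Mtau} such that $M$ exceeds the corresponding quotient, and take
\[
H(\eta)=\frac{b-1-\eta}{2\tau}\quad\text{for }\eta\le b-2,\qquad H(\eta)=\frac{\ee^{\,b-2-\eta}}{2\tau}\quad\text{for }\eta\ge b-2 .
\]
This function is $C^1$ and convex, so $\eta/\tau+2H\ge(b-1)/\tau$, with equality at $\eta=0$. Moreover
\[
\int_0^\infty(H-H')^2\dd\eta=\frac{b^3-8}{12\tau^2}+\frac1{2\tau^2}=\frac{b^3-2}{12\tau^2}.
\]
Therefore
\[
\Gamma_H-M=\frac{(b-1-\tau)M}{\tau}-\frac{\pi(b^3-2)}{3\tau^2}>0 .\qedhere
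\]
\end{proof}

\section{Lower bound on the free energy}\label{sec:lower}

No time variable appears in this section. We fix a positive $C^1$ function $\rho\in L^1\cap L^\infty$, of mass $M$ and finite second moment $I$, and a function $\phi\in H^2$ with $\|\phi\|_2\le L$. We assume that $\DD=\DD[\rho,\phi]$ is finite and put
\[
\Lambda:=\sqrt{2+\DD}.
\]
The constants $C$ depend only on $M$, $L$ and $\tau$, and in Section~\ref{sec:single} also on the two parameters $m_*$ and $\eps$ introduced there.

Let $h:=\phi-V$. Then $(1-\Delta)h=\phi-(\Delta\phi+\rho)$, so that
\begin{equation}\label{h}
\|h\|_{H^2}\le C\Lambda .
\end{equation}
Completing the square gives $\frac12\|\phi\|_{H^1}^2-\int\rho\phi=\frac12\|h\|_{H^1}^2-\frac12\int\rho V$, and hence
\begin{equation}\label{EV}
\EE[\rho,\phi]\ge\int\rho\log\rho\dd x-\frac12\int\rho V\dd x-\frac{L^2}2 .
\end{equation}

\subsection{The local virial estimate}
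We introduce
\[
Q(x,\sigma):=m(x,\sigma)\,\big|m(x,\sigma)-8\pi\big|,\qquad S(x,\sigma):=\sup_{|y-x|\le2\sigma}|y-x|\,V(y).
\]
The next lemma says that, at most small scales, the mass of a disc is close to $0$ or to $8\pi$.

\begin{lemma}[Summability over the scales]\label{virial}
Let $N\ge1$, $r:=1/(\Lambda^2N)$, $0<\sigma_0\le r$ and $x\in\R^2$. If $S(x,\sigma)\le2N$ for all $\sigma\le\sigma_0$, then
\[
\int_0^{\sigma_0}Q(x,\sigma)\frac{\dd\sigma}\sigma\le C ,
\]
where $C$ does not depend on $N$, $\sigma_0$ or $x$.
\end{lemma}

\begin{proof}
Fix a smooth function $\psi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\sigma\le\sigma_0$ we apply \eqref{slope} to
\[
\zeta(y)=(y-x)\,\psi\big(|y-x|/\sigma\big),
\]
which satisfies $|\zeta|\le2\sigma$ and $|\nabla\zeta|\le C$. This gives
\begin{equation}\label{v0}
\Big|\int\rho\Div\zeta\dd y+\int\rho\,\zeta\cdot\nabla V\dd y+\int\rho\,\zeta\cdot\nabla h\dd y\Big|\le C\Lambda\sigma .
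\end{equation}
We write $m=m(x,\sigma)$ and
\[
R(\sigma):=\int_{|y-x|>\sigma}\frac{\sigma}{|y-x|}\,\rho(y)\dd y,\qquad\text{so that}\qquad\int_0^\infty R(\sigma)\frac{\dd\sigma}{\sigma}=M .
\]

\noindent$\bullet$ The first term in \eqref{v0} equals $2m+O(R(\sigma))$.

\noindent$\bullet$ Since $\nabla G$ is odd, the second term equals
\[
\frac12\iint\big(\zeta(y)-\zeta(z)\big)\cdot\nabla G(y-z)\,\rho(y)\rho(z)\dd y\dd z .
\]
If $y$ and $z$ both lie in $B(x,\sigma)$, the kernel is $-1/(2\pi)+O(\sigma)$ by \eqref{G}. Otherwise we may assume by symmetry that $|z-x|>\sigma$, and we claim that the kernel is bounded by $C\sigma/|z-x|$. For $|z-x|\le4\sigma$ this follows from the Lipschitz bound on $\zeta$. For $|z-x|>4\sigma$ the kernel vanishes unless $|y-x|\le2\sigma$, and then $|y-z|\ge|z-x|/2$, which gives the claim. The second term is therefore $-m^2/(4\pi)+O(\sigma+R(\sigma))$.

\noindent$\bullet$ For the third term, let $f:=|\zeta|\rho$. Then $G*f\le2\sigma V$, and so
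\[
\|f\|_{H^{-1}}^2=\int f\,(G*f)\dd y\le2\sigma M\,S(x,\sigma)\le4\sigma MN .
\]
By \eqref{h}, the function $|\nabla h|$ has $H^1$ norm at most $C\Lambda$. Thus the third term is bounded by $C\Lambda\sqrt{\sigma N}$.

\smallskip
As $2m-m^2/(4\pi)=m(8\pi-m)/(4\pi)$ and $\sigma\le1\le N$, we conclude that
\[
Q(x,\sigma)\le C\big(R(\sigma)+\Lambda\sqrt{\sigma N}\big).
\]
It remains to integrate with respect to ${\rm d}\sigma/\sigma$ and to note that $\Lambda\sqrt{rN}=1$.
\end{proof}

Since $r\le1/2$, additive constants can be absorbed in $C\log(1/r)$, and we shall do so. We shall also use the following elementary facts, valid for $0<m_*<8\pi$:
\begin{equation}\label{elem}
\begin{gathered}
m\le8\pi+\frac Q{8\pi}\quad\text{always},\\
m\le\frac{Q}{8\pi-m_*}\quad\text{if }m\le m_*,\qquad |m-8\pi|\le\frac Q{m_*}\quad\text{if }m\ge m_* .
\end{gathered}
\end{equation}

\subsection{General densities}

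\begin{proposition}[Lower bound for any mass]\label{lower1}
We have
\[
-\EE[\rho,\phi]\le\frac I4+C\log(2+\DD)+C\log\log\big(4+\|\rho\|_\infty\big).
\]
\end{proposition}

\begin{proof}
Take $N:=1+\|V\|_\infty$ and $r=1/(\Lambda^2N)$. Inserting $m(x,\sigma)\le\min\{M,\pi\sigma^2\|\rho\|_\infty\}$ in \eqref{Vm} gives $N\le C\log(4+\|\rho\|_\infty)$. With this $N$, Lemma~\ref{virial} applies at every point with $\sigma_0=r$. Define
\[
\ell(x):=\sup\{\sigma\le1:\ m(x,\sigma)\le4\pi\}.
\]

\noindent{\bf Step 1 -} We bound the potential by splitting the integral in \eqref{Vm}. By \eqref{elem} with $m_*=4\pi$, the range $\sigma\le\min\{\ell(x),r\}$ contributes at most $C$, and the range $\ell(x)\le\sigma\le r$ at most $8\pi\log(1/\ell(x))+C$. The range $r\le\sigma\le1$ contributes at most $M\log(1/r)$. Hence
\begin{equation}\label{Vl}
V(x)\le4\log\frac1{\ell(x)}+C\log\frac1r .
\end{equation}

\noindent{\bf Step 2 -} We bound the entropy. Since $\int m(x,\sigma)\dd x=\pi\sigma^2M$, the set $\{\ell<\sigma\}$ has area at most $M\sigma^2/4$ for $\sigma\le1$. Also $\ell\ge\min\{1,2\|\rho\|_\infty^{-1/2}\}$. It follows that $q:=\ell^{-2}\ee^{-|x|^2/4}$ satisfies
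\[
\int q\dd x\le4\pi+\frac M4+\int_{\inf\ell}^1\frac2{\sigma^3}\,\frac{M\sigma^2}4\dd\sigma\le C\log(4+\|\rho\|_\infty).
\]
Then \eqref{gibbs} gives
\[
\int\rho\log\rho\dd x\ge2\int\rho\log\frac1\ell\dd x-\frac I4-C\log\log(4+\|\rho\|_\infty).
\]
When this inequality and \eqref{Vl} are inserted in \eqref{EV}, the terms containing $\ell$ cancel. Since $\log(1/r)=\log(2+\DD)+\log N$, the result follows.
\end{proof}

\subsection{Densities with one concentration point}\label{sec:single}
Let $0<m_*<8\pi$ and $0<\eps\le1/4$. We say that $\rho$ has property ${\rm P}(m_*,\eps)$ if there are $x_0\in\R^2$ and $\lambda\in(0,1]$ such that the function
\[
\ell(x):=\min\{1,\ \lambda+|x-x_0|\}
\]
satisfies
\begin{equation}\label{P}
m\big(x,\eps\ell(x)\big)\le m_*\quad\text{for all }x\in\R^2,\qquad\text{and}\qquad m(x_0,\lambda)=m_*\quad\text{if }\lambda<1 .
\end{equation}
Under this condition the dependence on $\|\rho\|_\infty$ disappears.

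\begin{proposition}[Improved lower bound]\label{lower2}
If $\rho$ has property ${\rm P}(m_*,\eps)$, then
\[
-\EE[\rho,\phi]\le\frac I4+C\log(2+\DD).
\]
\end{proposition}

\begin{proof}
This time we take $N:=1+\|\ell V\|_\infty$, which is finite, and again $r=1/(\Lambda^2N)$.

\noindent{\bf Step 1 -} We apply Lemma~\ref{virial} in two situations. If $\sigma\le\eps\ell(x)$ and $|y-x|\le2\sigma$, then $\ell(y)\ge\ell(x)-2\sigma\ge2\sigma\ge|y-x|$, so that $S(x,\sigma)\le N$. If $|y-x_0|\le2$, then $|y-x_0|\le2\ell(y)$, so that $S(x_0,\sigma)\le2N$ for $\sigma\le1$. Consequently
\begin{equation}\label{two}
\int_0^{\min\{r,\eps\ell(x)\}}Q(x,\sigma)\frac{\dd\sigma}\sigma\le C\quad\text{for all }x,\qquad\int_0^rQ(x_0,\sigma)\frac{\dd\sigma}\sigma\le C .
\end{equation}

\noindent{\bf Step 2 -} We show that \eqref{Vl} holds with the present $\ell$ and $r$. The interval $(0,1)$ in \eqref{Vm} is covered by four ranges, some of which may be empty.
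\begin{itemize}
\item For $\sigma\le\min\{r,\eps\ell(x)\}$ we have $m(x,\sigma)\le m_*$. The contribution is at most $C$, by \eqref{elem} and \eqref{two}.
\item The range $\eps\ell(x)\le\sigma\le\ell(x)$ contributes at most $M\log(1/\eps)$.
\item For $\ell(x)\le\sigma\le r/2$ we have $|x-x_0|\le\sigma$, and thus $m(x,\sigma)\le m(x_0,2\sigma)$. The contribution is at most $8\pi\log(1/\ell(x))+C$, by \eqref{elem} and \eqref{two}.
\item The range $r/2\le\sigma\le1$ contributes at most $M\log(2/r)$.
\end{itemize}
This proves \eqref{Vl}. Multiplying it by $\ell(x)\le1$, we get $N\le C\log(\Lambda^2N)$. Hence $N\le C\Lambda$, and
\begin{equation}\label{rD}
\log\frac1r\le C\log(2+\DD).
\end{equation}

\noindent{\bf Step 3 -} We show that little mass lies at the scales between $\lambda$ and $1$. Let $\omega:=\max\{\lambda/\ell,\ell\}$, which takes values in $(0,1]$. Then
\[
\int\rho\log\frac1\omega\dd x=\int_0^\infty a(s)\dd s,\qquad a(s):=\int_{\{\lambda\ee^{s}<\ell<\ee^{-s}\}}\rho\dd x .
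\]
For $s\le\log(1/r)$ we use $a(s)\le M$. Let $s>\log(1/r)\ge\log2$. Then $a(s)=0$ unless $\lambda\ee^s<\ee^{-s}$. In that case $\lambda<1$, the radii $\lambda\ee^s/2$ and $\ee^{-s}$ both belong to $[\lambda,r]$, and the set of integration lies in the annulus about $x_0$ with these radii. Thus
\[
a(s)\le\big|m(x_0,\ee^{-s})-8\pi\big|+\big|m(x_0,\lambda\ee^s/2)-8\pi\big| .
\]
By \eqref{P}, $m(x_0,\sigma)\ge m_*$ for $\sigma\ge\lambda$. So \eqref{elem} and \eqref{two} show that the integral of $a$ over $s>\log(1/r)$ is at most $C$. Altogether,
\begin{equation}\label{omega}
\int\rho\log\frac1\omega\dd x\le C\log\frac1r .
\end{equation}

\noindent{\bf Step 4 -} The function $q:=\omega\,\ell^{-2}\ee^{-|x|^2/4}$ satisfies
\[
\int q\dd x\le4\pi+2\pi\int_\lambda^1\Big(\frac\lambda{s^2}+1\Big)\dd s\le8\pi .
\]
By \eqref{gibbs} and \eqref{omega},
\[
\int\rho\log\rho\dd x\ge2\int\rho\log\frac1\ell\dd x-\frac I4-C\log\frac1r .
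\]
We conclude with \eqref{EV}, \eqref{Vl} and \eqref{rD}.
\end{proof}

\section{Blow-up}

\subsection{Location of the concentration}

\begin{lemma}[Sufficient conditions for property P]\label{checkP}
Let $\rho\in L^1\cap L^\infty$ be positive and have mass $M$.
\begin{itemize}
\item[(a)] If $8\pi<M<16\pi$, then $\rho$ has property ${\rm P}(4\pi+M/4,\,1/4)$.
\item[(b)] If $\rho$ is invariant under the rotation of angle $2\pi/k$, with $k\ge2$ and $M<8\pi k$, then $\rho$ has property ${\rm P}(M/k,\,1/(4k))$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The number $m_*=4\pi+M/4$ lies in $(M/2,8\pi)$. The function $\sigma\mapsto\max_xm(x,\sigma)$ is continuous and non-decreasing, and goes from $0$ to $M$. Choose $\lambda_0$ and $x_0$ with $m(x_0,\lambda_0)=\max_xm(x,\lambda_0)=m_*$, and set $\lambda=\min\{1,\lambda_0\}$.

If $\ell(x)/4\le\lambda_0$, then $m(x,\ell(x)/4)\le m_*$. Otherwise $\lambda=\lambda_0$ and $|x-x_0|>3\lambda$, so that $|x-x_0|-\ell(x)/4>2\lambda$. The disc $B(x,\ell(x)/4)$ is then disjoint from $B(x_0,\lambda)$, and its mass is at most $M-m_*<m_*$.

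(b) Let $m_*=M/k$, $\eps=1/(4k)$ and $x_0=0$. Define $\lambda_0$ by $m(0,\lambda_0)=m_*$ and set $\lambda=\min\{1,\lambda_0\}$. If $|x|\le\lambda/2$, then $B(x,\eps\ell(x))\subset B(0,\lambda)$, whose mass is at most $m_*$. If $|x|>\lambda/2$, then $\eps\ell(x)\le3|x|/(4k)<|x|\sin(\pi/k)$. The $k$ rotated copies of $B(x,\eps\ell(x))$ are then disjoint, so each has mass at most $M/k$.
\end{proof}

\subsection{Proof of Theorems~\ref{main1} and~\ref{main2}}

\begin{proof}[Proof of Theorem~\ref{main1}]
If $T_*<\infty$, then $\rho$ is unbounded and there is nothing more to prove. Assume that $T_*=\infty$ and set
\[
Y(t):=-\EE(t)-M\log t,\qquad\text{so that}\qquad t\,Y'(t)=t\,\DD(t)-M\quad\text{a.e.}
\]

\noindent$\bullet$ Lower bound on $Y$: by Corollary~\ref{decay},
\begin{equation}\label{Ylow}
Y(t)\ge\delta\log t+\frac{I(t)}{2t}-C\qquad\text{for }t\ge1 .
\end{equation}
In particular $Y(t)\to\infty$.

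\noindent$\bullet$ Upper bound on $Y$: for $t\ge1$ consider the pair
\[
\tilde\rho(x)=t\,\rho(t,\sqrt t\,x),\qquad\tilde\phi(x)=\phi(t,\sqrt t\,x).
\]
It has mass $M$, second moment $I(t)/t$, free energy $-Y(t)$ and dissipation $t\DD(t)$. Moreover $\|\tilde\phi\|_2\le L$ by \eqref{L2}. The results of Section~\ref{sec:lower} therefore apply for a.e.\ $t\ge1$, with constants independent of $t$, and give
\[
Y(t)\le\frac{I(t)}{4t}+C\log\big(2+t\DD(t)\big)+CZ(t).
\]
In general $Z(t)=\log\log(4+t\|\rho(t)\|_\infty)$, by Proposition~\ref{lower1}. Under the assumptions of (ii) or (iii) we may take $Z=0$, by Lemma~\ref{checkP} and Proposition~\ref{lower2}. Since \eqref{Ylow} implies $I(t)/(4t)\le(Y(t)+C)/2$, there is $C_1>0$ such that
\begin{equation}\label{Yup}
Y(t)\le C_1\log\big(2+t\DD(t)\big)+C_1Z(t)\qquad\text{for a.e. }t\ge1 .
\end{equation}

\noindent$\bullet$ Conclusion: suppose that
\begin{equation}\label{Zsmall}
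Z(t)\le\frac{\delta}{4C_1}\log t\qquad\text{for all large }t .
\end{equation}
Then $C_1Z\le Y/2$ for large $t$, by \eqref{Ylow}. With $c=1/(2C_1)$, the bound \eqref{Yup} becomes $2+t\DD\ge\ee^{cY}$. As $Y\to\infty$, we obtain $tY'\ge\ee^{cY}/2$, that is,
\[
\frac{\rm d}{{\rm d}t}\,\ee^{-cY(t)}\le-\frac c{2t}\qquad\text{for a.e.\ large }t .
\]
This is impossible, because $\ee^{-cY}$ is positive. So \eqref{Zsmall} fails.

In cases (ii) and (iii), where $Z=0$, this is a contradiction, and hence $T_*<\infty$. In general it yields times $t_j\to\infty$ with
\[
\log\big(4+t_j\|\rho(t_j)\|_\infty\big)>t_j^{\,\delta/(4C_1)},
\]
which proves (i) with $\gamma=\delta/(8C_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Take the self-similar solution given by Lemma~\ref{selfsim} below, with $a$ large, and start it at time $1$.
\end{proof}

\appendix
\section{Self-similar solutions}

Radial self-similar solutions of \eqref{ks} are studied in \cite{NSY,BCD}, and the formulation by cumulated densities used here follows \cite{BCD}. For $a>0$, let $(\mu,\nu)$ be the solution, regular at $\eta=0$, of
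\begin{equation}\label{ode}
\nu'+\nu=\mu',\qquad\frac{\mu''}{\mu'}=-\frac{\nu}{4\pi\eta}-\frac1\tau,\qquad\mu(0)=\nu(0)=0,\quad\mu'(0)=a .
\end{equation}
The equations give
\begin{equation}\label{odeb}
0<\mu'\le a\,\ee^{-\eta/\tau},\qquad\ee^{-\eta}\mu\le\nu\le\mu .
\end{equation}
So the solution exists for all $\eta>0$, and $\mu'$ and $\nu$ decay exponentially. With $\eta=\tau|x|^2/(4t)$, the pair
\[
\rho=\frac{\tau\,\mu'(\eta)}{4\pi t},\qquad\phi=\int_\eta^\infty\frac{\nu(s)}{4\pi s}\dd s
\]
solves \eqref{ks} for $t>0$. It has mass $M_a:=\mu(\infty)$, satisfies \eqref{data} at $t=1$, and is bounded for $t\ge1$.

\begin{lemma}[Concentrated profiles]\label{selfsim}
If $\tau>1/2$, then $M_a>8\pi$ for all large $a$.
\end{lemma}

\begin{proof}
Multiply the second equation in \eqref{ode} by $\eta\mu'$ and integrate. We have $\int\eta\mu''=-M_a$ and $\int\eta\mu'=\int(M_a-\mu)$, and also
\[
\int\nu\mu'=\int\nu'(M_a-\mu)=\frac{M_a^2}2-\int\nu\,(M_a-\mu).
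\]
This gives
\begin{equation}\label{poho}
\frac{M_a(M_a-8\pi)}{8\pi}=\int_0^\infty\Big(\frac\nu{4\pi}-\frac1\tau\Big)(M_a-\mu)\dd\eta .
\end{equation}

Suppose that $M_a\le8\pi$ along a sequence $a\to\infty$. By continuous dependence in the rescaled equations, $z\mapsto\mu(z/a)$ converges in $C^1_{\rm loc}([0,\infty))$ to $8\pi z/(8\pi+z)$. In particular $\mu(\eta)\to8\pi$ for each $\eta>0$. Fix $\theta\in(1/\tau,2)$. By \eqref{odeb} there are $z_0,\eta_0>0$ such that $\nu\ge4\pi\theta$ on $[z_0/a,\eta_0]$ for large $a$. Let $p:=\mu'(\eta_0)$. We split the integral in \eqref{poho} into three parts.

\noindent$\bullet$ Since $\nu\le8\pi$, the function $\eta^2\ee^{\eta/\tau}\mu'$ is non-decreasing. Comparing its values at $z_0/a$ and $\eta_0$, we get $1/a\le Cp$. So the integral over $[0,z_0/a]$ is at least $-C/a\ge-Cp$.

\noindent$\bullet$ For $\eta\ge\eta_0$ we have $M_a-\mu\le\tau p\,\ee^{-(\eta-\eta_0)/\tau}$. So the integral over $[\eta_0,\infty)$ is at least $-\tau p$.

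\noindent$\bullet$ By \eqref{odeb}, $\liminf\nu(s)\ge8\pi(1-s)$ for each $s>0$. Then \eqref{ode} and Fatou's lemma give, for $0<\eta<\eta_0$,
\[
\liminf\frac{\mu'(\eta)}p\ge\ee^{-2\eta_0}\frac{\eta_0^2}{\eta^2},\qquad\liminf\frac{M_a-\mu(\eta)}p\ge\ee^{-2\eta_0}\eta_0^2\Big(\frac1\eta-\frac1{\eta_0}\Big).
\]
The last function is not integrable at $0$, and $\nu/(4\pi)-1/\tau\ge\theta-1/\tau>0$ on $[z_0/a,\eta_0]$. By Fatou's lemma again, the integral over this interval, divided by $p$, tends to $+\infty$.

The right-hand side of \eqref{poho} is thus positive for large $a$, which contradicts $M_a\le8\pi$.
\end{proof}

\end{document}
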